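\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Lam}{\Lambda}
\newcommand{\om}{\omega}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Fractional Moments and Diverging Fluctuations\\ of Directed Polymers in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At low temperature, the directed polymer on a tree freezes. All sufficiently small moments of its partition function grow at the quenched rate, which is to say that the one-step replica symmetry breaking bound is exact. Whether this mean-field picture holds on $\Z^d$ for large $d$ is a long-standing question.

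We prove that it fails in every dimension, throughout the very strong disorder phase and at zero temperature. Every fractional moment grows strictly faster than the quenched rate, with an explicit lower bound on the gap. We deduce that the free energy of the polymer started from a suitable box is not tight, and that its variance is at least a power of the logarithm of the length.

The proof uses a combination of slicing, concentration and a Guerra-type bound, resembling the one used by Ben Arous and Kivimae for the elastic manifold. We apply the bound to an environment from which certain rare regions have been removed, and then put these regions back at random times.
\end{abstract}

\tableofcontents

\section{Introduction}

A directed polymer is a disordered elastic system with one internal dimension. It is a path in $d$ transversal dimensions, attracted by a random potential and held back by an elastic energy. Its free energy is also a basic model of an interface in the Kardar--Parisi--Zhang (KPZ) class. We refer to \cite{Comets} for background.

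There are two mean-field versions of the model. Derrida and Spohn \cite{DS} replaced the lattice by a tree, and M\'ezard and Parisi \cite{MP} sent the transversal dimension to infinity. For short-range disorder, both found a low temperature phase with one step of replica symmetry breaking. On the tree, this means that there is a Parisi parameter $m_c>0$ below which the exponential moments of the free energy grow at exactly the quenched rate. The fluctuations of the free energy are then of order one.

It has been debated for decades whether this behavior sets in at some finite dimension. In this paper we show that it does not: $m_c=0$ in every finite dimension. As a consequence we obtain a diverging lower bound on fluctuations of the free energy that is valid in all dimensions.

\subsection{Results on the Free Energy}

Fix $d\ge1$ and an elastic energy $W:\Z^d\to\R\cup\{\infty\}$, which is finite on a non-empty finite set. The standard polymer has $W=0$ on the unit vectors and $W=\infty$ elsewhere. A truncated quadratic $W$ gives a lattice version of the massless elastic manifold of \cite{BK}, with internal dimension one and with $d$ in the role of $N$.

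Let $(\om(t,x))_{t\ge1,x\in\Z^d}$ be i.i.d., with $\E e^{\lambda\om}<\infty$ for all $\lambda\in\R$. Fix an inverse temperature $\beta\in(0,\infty]$, and write
\[
\bigoplus_i a_i=\beta^{-1}\log\sum_i e^{\beta a_i}\quad\text{if }\beta<\infty,\qquad \bigoplus_i a_i=\max_i a_i\quad\text{if }\beta=\infty .
\]
The point-to-point free energy is
\[
G_{s,t}(x,y)=\bigoplus_{u:\;u_s=x,\;u_t=y}\ \sum_{i=s+1}^{t}\big(\om(i,u_i)-W(u_i-u_{i-1})\big),
\]
which is $-\infty$ if no admissible path exists. For finite $A\subseteq\Z^d$, the free energy of the polymer started from $A$ is
\[
h_t(A)=\bigoplus_{x\in A}\bigoplus_{y\in\Z^d}G_{0,t}(x,y),\qquad h_t=h_t(\{0\}).
\]
For $\beta=\infty$ these are last passage times. For finite $m\in(0,\beta]$ we set
\[
\Lam(0)=\lim_{t\to\infty}\frac1t\E h_t,\qquad \Lam(m)=\lim_{t\to\infty}\frac1{mt}\log\E e^{mh_t}.
\]
These limits exist, and $\Lam$ is non-decreasing (Lemma \ref{lem:additivity}). The value $\Lam(0)$ is the quenched free energy, and $\Lam(\beta)$ is the annealed one. Our only further assumption is that
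\begin{equation}\label{eq:strong}
\Lam(m_0)>\Lam(0)\quad\text{for some finite }m_0\in(0,\beta].
\end{equation}
For $\beta<\infty$ this is the definition of very strong disorder. If $\om$ is unbounded above, then (\ref{eq:strong}) holds for all large $\beta$ and for $\beta=\infty$. Indeed, a single path gives $\Lam(m)\ge m^{-1}\log\E e^{m\om}-\min W$, while $\Lam(0)$ is non-increasing in $\beta$.

Our bounds involve three constants, which depend only on the dimension:
\begin{equation}\label{eq:constants}
a=4d+5,\qquad \eta=\frac1{8a},\qquad \gamma=\frac{-\log(1-\eta)}{\log(24a)}>0 .
\end{equation}
We have not tried to optimize them.

\subsubsection{Results for the Fractional Moments}

On the tree, $\Lam$ is constant on $[0,m_c]$. Our main result is that the lattice has no such interval.

\begin{theorem}\label{thm:moments}
Assume (\ref{eq:strong}). There is $C<\infty$ such that for all $0<m\le m_0$,
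\[
\Lam(m)-\Lam(0)\ge\exp\big(-Cm^{-1/\gamma}\big).
\]
\end{theorem}

In particular, $\E e^{m(h_t-\E h_t)}$ grows exponentially in $t$ for every $m>0$. Since $m\Lam(m)$ is convex and $\Lam$ is continuous at $0$ (Lemma \ref{lem:concentration}), it also follows that $\Lam$ is strictly increasing. Equivalently, the polymer is intermittent at every fractional order.

On the tree, the large deviation rate function for the upper tail leaves zero with slope $m_c$. On the lattice this slope vanishes.

\begin{corr}\label{cor:tail}
Assume (\ref{eq:strong}). There is $C<\infty$ such that for all small $\epsilon>0$,
\[
\liminf_{t\to\infty}\frac1t\log\P\big(h_t\ge t(\Lam(0)+\epsilon)\big)\ge-\frac{C\epsilon}{(\log(1/\epsilon))^{\gamma}} .
\]
\end{corr}

\subsubsection{Results for the Fluctuations}

Let $B_R=\{0,\dots,R-1\}^d$. Up to a constant, $h_t(B_R)$ is the free energy of the polymer whose starting point is uniform on $B_R$.

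\begin{theorem}\label{thm:fluct}
Assume (\ref{eq:strong}). There is $c>0$ such that for every large $T$, there are integers $t\in[T,2T]$ and $R\in[1,T]$ with the following property. If $X$ and $X'$ are independent copies of $h_t(B_R)$, then
\[
\P\big(X-X'\ge c(\log T)^{\gamma}\big)\ge2^{-d-3}.
\]
In particular $\mathrm{Var}(h_t(B_R))\ge 2^{-d-4}c^2(\log T)^{2\gamma}$, and the family $(h_t(B_R))_{t,R\ge1}$ is not tight under any centering.
\end{theorem}

\begin{remark}
The assumption (\ref{eq:strong}) is needed. Take the standard polymer with $\beta<\infty$. If (\ref{eq:strong}) fails, then by Junk and Lacoin \cite{JL1,JL2} weak disorder holds, so $Z_t=e^{\beta h_t}/\E e^{\beta h_t}$ has a positive almost sure limit. The average of the translates of $Z_t$ over $B_R$ has mean one. By Markov's inequality, it is at least $\epsilon/2$ with probability at least $1-2\P(Z_t<\epsilon)$. The family in Theorem \ref{thm:fluct} is therefore tight after centering, and so its non-tightness characterizes strong disorder.
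\end{remark}

\begin{remark}
We do not prove that one may take $R=1$ in Theorem \ref{thm:fluct}, nor that the fluctuation exponent is positive. Our results exclude a tree-like phase in every dimension. They do not exclude a phase with polylogarithmic fluctuations.
\end{remark}

\subsection{Outline of the Proof}

Ben Arous and Kivimae \cite{BK} cut the configuration space of the elastic manifold into slices, use concentration and Laplace's method to reassemble them, and bound each slice from above by Guerra's replica symmetry breaking bound \cite{Guerra}. Our argument resembles this scheme. Our slices are obtained by fixing the position of the path at the multiples of a time $t$. With a single Parisi parameter $m$, Guerra's bound needs no interpolation and becomes the fractional moment inequality of Comets and Vargas \cite{CV},
\begin{equation}\label{eq:onestep}
\Lam(0)\le\frac1{mt}\log S_t(m),\qquad S_t(m):=\sum_{x\in\Z^d}\E e^{mG_{0,t}(0,x)} .
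\end{equation}
We read it as a \emph{lower} bound on $S_t(m)$. It says that, under the weight $e^{mG}$, the entropy of the endpoint pays for the cost of pinning it.

Normalize $\Lam(0)=0$, and suppose that $\Lam(m')>0$. Then the environment contains \emph{peaks}. These are short stretches in which the polymer gains $y$, and they occur with probability about $e^{-m'y}$ (Lemma \ref{lem:peaks}). For $m$ slightly below $m'$, a peak has weight $e^{-(m'-m)y}$ in the $m$-th moment. This is small, but by (\ref{eq:onestep}) it costs nothing to travel to a peak, and there are about $T$ times at which to arrive if we wait for a time of order $T$. If the resulting contributions can be added, they give $\Lam(m)>0$ as soon as $Te^{-(m'-m)y}$ is large.

To add them, we need disjoint events, and so the peak must be the first one in the whole region that the polymer can reach. This is where the dimension enters. The region has polynomial volume, so a peak of height $y=O(\log T/m')$ is typically absent from it. The key step is that (\ref{eq:onestep}) essentially survives the removal of all environments containing a peak (Lemma \ref{lem:clear}). We can then lower $m$ by a fixed factor at the price of raising the time scale to a fixed power. On a tree the volume is exponential, and the argument breaks down as it must.

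In Section \ref{sec:fluct} we deduce Corollary \ref{cor:tail} and Theorem \ref{thm:fluct} from Theorem \ref{thm:moments}. In Section \ref{sec:lower} we reduce Theorem \ref{thm:moments} to a single step of the iteration, and Section \ref{sec:step} proves that step. Appendix \ref{sec:app} contains the standard estimates that we use.

\subsection{Related Works}

We begin with the mean-field models. Tightness on the tree is classical; see \cite{AR} for the zero temperature case. Cook and Derrida \cite{CD} developed a $1/d$ expansion around the tree. The free energy of the elastic manifold in the limit of infinite transversal dimension was computed rigorously in \cite{BK}, and the polymer is studied in this limit in \cite{BK2}. In physics, a finite upper critical dimension for the KPZ class has been argued for in \cite{LK,CM}, and against in \cite{MPPR}.

Fractional moments have mostly been used to bound the quenched free energy from above, following \cite{CV}. Comets and Vargas also show that the bounds (\ref{eq:onestep}) become sharp after optimizing over both $t$ and $m$. Theorem \ref{thm:moments} says that no fixed $m>0$ suffices, however large $t$ is. For the Sherrington--Kirkpatrick model, the analogous gap and its link with fluctuations were recently analyzed by Aronow and Lopatto \cite{AL}.

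Diverging lower bounds on fluctuations are known in the plane, that is, for $d=1$. See \cite{NP,PP} for first passage percolation and \cite{Piza,BC} for directed models. In higher dimensions, the divergence of the variance is a well-known open problem \cite{ADH}. Related quantities have been bounded from below. Nakajima \cite{Nakajima} gives a logarithmic bound on the fluctuations of the whole shape in first passage percolation, and \cite{DEHP} treats minimal surfaces in a random environment. To our knowledge, for $d\ge3$ and light-tailed weights, neither the inequality $\Lam(m)>\Lam(0)$ for all $m>0$ nor a diverging lower bound on the variance of a free energy $h_t(A)$ was known.

The closest precedent for our method is the work of Junk \cite{Junk} and of Junk and Lacoin \cite{JL1,JL2}. They balance the probability of an exceptional region against the number of space-time sites available to it, in order to study moments of order larger than one in weak disorder and the critical point. Sending a polymer to rare favorable stretches is also a standard strategy for copolymers \cite{BG}. What we add is the bound of Lemma \ref{lem:clear}, and its iteration in the Parisi parameter.

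\subsection{Notation}

From now on we assume (\ref{eq:strong}), and we add a constant to $\om$ so that $\Lam(0)=0$. Constants $c,C>0$, and the meaning of ``large'', depend only on $d$, $W$, $\beta$, $m_0$ and the law of $\om$.

Fix an integer $\rho\ge1$ such that $W=\infty$ outside $[-\rho,\rho]^d$, and let $K_t=[-\rho t,\rho t]^d\cap\Z^d$. Then $|K_t|\le Ct^d$ for $t\geq1$, and $G_{s,s+t}(x,\cdot)$ depends only on the weights at times $s+1,\dots,s+t$ and at sites in $x+K_t$. We will repeatedly use that, for $r\le s\le t$ and $0<m\le\beta$,
\begin{equation}\label{eq:split}
G_{r,t}(x,z)=\bigoplus_y\big(G_{r,s}(x,y)+G_{s,t}(y,z)\big),\qquad
\max_i e^{ma_i}\le e^{m\bigoplus_ia_i}\le\sum_ie^{ma_i}.
\end{equation}
Lemmas \ref{lem:additivity} and \ref{lem:concentration} give
\begin{equation}\label{eq:S}
e^{tm\Lam(m)}\le S_t(m)\le|K_t|e^{tm\Lam(m)}
\end{equation}
and
\begin{equation}\label{eq:typical}
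\lim_{t\to\infty}\P\big(|h_t|>t^{2/3}\big)=0 .
\end{equation}
Finally, the probability of a peak of height $y$ and duration at most $\ell$ is
\[
\pi(\ell,y)=\max_{1\le n\le\ell}\ \max_{z\in\Z^d}\ \P\big(G_{0,n}(0,z)\ge y\big).
\]

\section{From Fractional Moments to Fluctuations}\label{sec:fluct}

In this section we prove Corollary \ref{cor:tail} and Theorem \ref{thm:fluct}, assuming Theorem \ref{thm:moments}. We first show that a large moment produces peaks of any prescribed height in a wide range. This lemma does not rely on Theorem \ref{thm:moments}, and it will be used again in Section \ref{sec:lower}.

\begin{lem}\label{lem:peaks}
The following holds for all large integers $\ell$. If $0<m\le m_0$, $m\Lam(m)\ge\ell^{-1/2}$ and $0<my\le\sqrt\ell/2$, then
\[
\pi(\ell,y)\ge\ell^{2-a}e^{-(1+\eta)my}.
\]
\end{lem}

\begin{proof}
Let $M_t=\max_zG_{0,t}(0,z)$, so that $M_0=0$, and let $\tau$ be the first time at which $M_t\ge y$. Let $S^*=\max_{0\le t\le\ell}S_t(m)$. By (\ref{eq:S}), for large $\ell$,
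\begin{equation}\label{eq:Sstar}
S^*\ge e^{\sqrt\ell}\ge2|K_\ell|e^{my}.
\end{equation}
Fix $t\le\ell$. On the event $\{\tau>t\}$ we have $\sum_ze^{mG_{0,t}(0,z)}\le|K_\ell|e^{my}$. On the event $\{\tau=s\}$ with $s\le t$, we use (\ref{eq:split}) to write
\[
\sum_ze^{mG_{0,t}(0,z)}\le e^{mM_s}\sum_{x\in K_\ell}\sum_ze^{mG_{s,t}(x,z)} .
\]
The double sum is independent of the weights up to time $s$, and its mean is at most $|K_\ell|S^*$. Taking expectations and maximizing over $t$ gives
\[
S^*\le|K_\ell|e^{my}+|K_\ell|\,S^*\,\E\big[e^{mM_\tau};\tau\le\ell\big].
\]
Together with (\ref{eq:Sstar}), this shows that $\E[e^{mM_\tau};\tau\le\ell]\ge(2|K_\ell|)^{-1}$.

Next we control the overshoot. Let $\om^*$ be the maximum of $|\om(t,x)|$ over $1\le t\le\ell$ and $x\in K_\ell$. On $\{\tau\le\ell\}$ we have $M_\tau\le M_{\tau-1}+C+\om^*\le y+C+\om^*$. Moreover, bounding a maximum by a sum,
\[
\E\exp\big(m_0(1+\eta^{-1})(C+\om^*)\big)\le C\ell|K_\ell| .
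\]
H\"older's inequality with exponents $1+\eta^{-1}$ and $1+\eta$ therefore yields
\[
(2|K_\ell|)^{-1}\le e^{my}\,(C\ell|K_\ell|)^{\eta/(1+\eta)}\,\P(\tau\le\ell)^{1/(1+\eta)} .
\]
As $\eta\le1$, we obtain $\P(\tau\le\ell)\ge c\ell^{-3d-1}e^{-(1+\eta)my}$. On the other hand, a union bound gives $\P(\tau\le\ell)\le\ell|K_\ell|\pi(\ell,y)$. Hence $\pi(\ell,y)\ge c\ell^{-4d-2}e^{-(1+\eta)my}$, and the claim follows because $a-2=4d+3$.
\end{proof}

Combined with Theorem \ref{thm:moments}, this gives peaks of more than logarithmic height with polynomial probability.

\begin{corr}\label{cor:tall}
There is $c_0>0$ such that $\pi\big(\ell,c_0(\log\ell)^{1+\gamma}\big)\ge\ell^{-a}$ for all large $\ell$.
\end{corr}

\begin{proof}
Let $m=c_0^{-1}(\log\ell)^{-\gamma}$. If $c_0$ is small enough, then for large $\ell$ Theorem \ref{thm:moments} gives $\Lam(m)\ge\ell^{-1/4}$, and so $m\Lam(m)\ge\ell^{-1/2}$. Now apply Lemma \ref{lem:peaks} with $my=\log\ell$.
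\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tail}]
Let $\ell=\lfloor1/\epsilon\rfloor$ and $y=c_0(\log\ell)^{1+\gamma}$, and let $(n,z)$ attain the maximum in $\pi(\ell,y)$. Put $j=\lceil2\epsilon t/y\rceil$. For small $\epsilon$ and large $t$ we have $jn\le t/2$.

The $j$ events $\{G_{in,(i+1)n}(iz,(i+1)z)\ge y\}$, $0\le i<j$, are independent, and each has probability at least $\ell^{-a}$. By (\ref{eq:typical}), for large $t$, the point-to-line free energy from $(jn,jz)$ to time $t$ is at least $-\epsilon t$ with probability at least $1/2$, independently of these events. When all of them occur, $h_t\ge jy-\epsilon t\ge\epsilon t$. Thus $\P(h_t\ge\epsilon t)\ge\frac12\ell^{-aj}$, which gives the claim.
\end{proof}

For Theorem \ref{thm:fluct}, we let $Q_t^R(u)=\inf\{s:\P(h_t(B_R)\le s)\ge u\}$ be the quantile function of $h_t(B_R)$. We first show that enlarging the starting set from a point to a large box increases the free energy by much more than a logarithm.

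\begin{lem}\label{lem:box}
Let $T$ be a large integer, and let $R$ be the largest power of two with $R\le T$. There are $t\in[T,2T]$ and $u\in[1/2,3/4]$ such that
\[
Q_t^R(u)-Q_t^1(u)\ge c(\log T)^{1+\gamma}.
\]
\end{lem}

\begin{proof}
Let $\ell=\lfloor T^{1/(2a+2)}\rfloor$ and $y=c_0(\log\ell)^{1+\gamma}$, and let $(n,z)$ attain the maximum in $\pi(\ell,y)$. The events $\{G_{0,n}(x,x+z)\ge y\}$, for $x\in B_R\cap(2\rho n+1)\Z^d$, are independent. There are at least $cT/\ell$ of them, and each has probability at least $\ell^{-a}$. The probability that none occurs is thus at most $e^{-c\sqrt T}\le\delta:=1/(4T)$.

If one of them occurs, let $x$ be the first such site in some fixed order. Then
\[
h_{t+n}(B_R)\ge y+\bigoplus_vG_{n,n+t}(x+z,v).
\]
Conditionally on the weights up to time $n$, the last term has the law of $h_t$. Therefore $\P(h_{t+n}(B_R)\le y+s)\le\delta+\P(h_t\le s)$ for every $s$, which implies
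\begin{equation}\label{eq:shift}
Q_{t+n}^R(u+\delta)\ge y+Q_t^1(u),\qquad 0<u<1-\delta .
\end{equation}
Let $k=\lfloor T/n\rfloor$. For $0\le i\le k$, put $t_i=T+in\in[T,2T]$ and $u_i=\frac12+i\delta\in[\frac12,\frac34]$. Summing (\ref{eq:shift}) along this sequence gives
\[
\sum_{i=1}^k\big(Q_{t_i}^R(u_i)-Q_{t_i}^1(u_i)\big)\ge ky+Q^1_{t_0}(u_0)-Q^1_{t_k}(u_k)\ge ky-2(2T)^{2/3},
\]
where the last step uses (\ref{eq:typical}). Since $n\le\ell\le T^{1/20}$, we have $k\ge T^{9/10}$ for large $T$. So one of the summands is at least $y-1\ge c(\log T)^{1+\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fluct}]
Take $t$, $u$ and $R=2^J$ from Lemma \ref{lem:box}, and let $u'=1-2^{-d}(1-u)$. The box $B_{2r}$ is a disjoint union of $2^d$ translates of $B_r$. So, with $C=\beta^{-1}d\log2$,
\[
\P\big(h_t(B_{2r})>s+C\big)\le2^d\,\P\big(h_t(B_r)>s\big),
\]
and hence $Q_t^{2r}(u)\le Q_t^r(u')+C$. Summing over $r=2^j$ we find that
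\[
\sum_{j=0}^{J-1}\big(Q_t^{2^j}(u')-Q_t^{2^j}(u)\big)\ge Q_t^R(u)-Q_t^1(u)-CJ\ge c(\log T)^{1+\gamma}-CJ .
\]
As $J\le\log_2T$, for large $T$ there is $r\le T$ with $Q_t^r(u')-Q_t^r(u)\ge c(\log T)^\gamma$. If $X$ and $X'$ are independent copies of $h_t(B_r)$, then
\[
\P\big(X\ge Q_t^r(u'),\ X'\le Q_t^r(u)\big)\ge(1-u')u=2^{-d}u(1-u)\ge2^{-d-3}.
\]
This is the first claim. The others follow from it, using $\mathrm{Var}(X)=\frac12\E(X-X')^2$.
\end{proof}

\section{Lowering the Parisi Parameter}\label{sec:lower}

We now turn to Theorem \ref{thm:moments}. The next proposition is a converse to Lemma \ref{lem:peaks}, with a polynomial gain. A peak with probability $p$ and height $y$ makes $\Lam(m)$ positive even if its weight $pe^{my}$ is as small as $T^{-1/2}$.

\begin{prop}\label{prop:step}
The following holds for all large integers $T$. If $0<m\le m_0$ and $y$ satisfy
\[
\pi(T^{1/a},y)\ge T^{-a},\qquad e^{my}\ge T^{a-1/2},
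\]
then $m\Lam(m)\ge1/(3T)$.
\end{prop}

We postpone its proof to Section \ref{sec:step}, and first use it to complete the proof of Theorem \ref{thm:moments}.

\begin{proof}[Proof of Theorem \ref{thm:moments}]
We claim that for all large integers $\ell$ and all $0<m'\le m_0$,
\begin{equation}\label{eq:induct}
m'\Lam(m')\ge\ell^{-1/2}\quad\Longrightarrow\quad m\Lam(m)\ge(\ell^{24a})^{-1/2},\qquad\text{where }m=(1-\eta)m' .
\end{equation}
To see this, let $T=\ell^{8a}$, and define $y$ by $m'y=(a-\frac14)\log T$. For large $\ell$ we have $m'y\le\sqrt\ell/2$, so Lemma \ref{lem:peaks} applies. Since $a\eta=1/8$, it gives
\[
\pi(T^{1/a},y)\ge\pi(\ell,y)\ge\ell^{-a}\,T^{-(1+\eta)(a-1/4)}\ge T^{-1/8}\,T^{-(a-1/8)}=T^{-a}.
\]
We also have $my=(1-\eta)(a-\frac14)\log T\ge(a-\frac12)\log T$. Proposition \ref{prop:step} then shows that $m\Lam(m)\ge1/(3\ell^{8a})\ge\ell^{-12a}$, which proves (\ref{eq:induct}).

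By (\ref{eq:strong}), we may fix a large $\ell_0$ with $m_0\Lam(m_0)\ge\ell_0^{-1/2}$. Let $m_j=(1-\eta)^jm_0$ and $\ell_j=\ell_0^{(24a)^j}$. By induction, $m_j\Lam(m_j)\ge\ell_j^{-1/2}$ for every $j\ge0$. The definition of $\gamma$ in (\ref{eq:constants}) gives
\[
\log\ell_j=(m_0/m_j)^{1/\gamma}\log\ell_0 .
\]
Given $0<m\le m_0$, choose $j$ with $(1-\eta)m<m_j\le m$. As $\Lam$ is non-decreasing,
\[
\Lam(m)\ge\Lam(m_j)\ge m_0^{-1}\ell_j^{-1/2}\ge\exp\big(-Cm^{-1/\gamma}\big). \qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{prop:step}}\label{sec:step}

Throughout this section, we fix $T$, $m$ and $y$ as in the proposition and set $p=T^{-a}$. We also fix $n\le T^{1/a}$ and $z\in\Z^d$ such that
\[
q:=\P\big(G_{0,n}(0,z)\ge y\big)\ge p .
\]
It is convenient to thin the peaks so that they have probability exactly $p$. Let $U(t,x)$ be i.i.d.\ uniform variables on $[0,1]$, independent of $\om$. By \emph{layer} $t$ we mean the variables $(\om(t,x),U(t,x))_{x\in\Z^d}$.

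\begin{defin}
A point $(t,x)$ with $t\geq0$ is \emph{marked} if $G_{t,t+n}(x,x+z)\ge y$ and $U(t+1,x)\le p/q$.
\end{defin}

This event has probability $p$. It depends only on the variables in layers $t+1,\dots,t+n$ at sites in $x+K_n$.

Let $\mathcal T$ be the set of multiples of $n$ in $[T,2T]$. For $t\in\mathcal T$, let $\mathcal C_t$ be the event that no point $(s,x)$ with $s\in\{0,n,\dots,t-n\}$ and $x\in K_{2T}$ is marked. It depends only on layers $1,\dots,t$.

\subsection{The One-Step Bound in the Absence of Marks}

With our normalization, (\ref{eq:onestep}) says that $S_t(m)\ge1$. We show that this remains essentially true on the event $\mathcal C_t$. It is not enough to know that $\mathcal C_t$ is likely, because $S_t(m)$ could be dominated by rare environments. Instead we go back to the quenched free energy, which does not feel such environments.

\begin{lem}\label{lem:clear}
If $T$ is large, then for every $t\in\mathcal T$,
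\[
S_t^{\circ}:=\sum_{x\in K_t}\E\big[e^{mG_{0,t}(0,x)};\,\mathcal C_t\big]\ge\frac12 .
\]
\end{lem}

\begin{proof}
Let $k=T^3$ and $L=kt$, so that $T^4\le L\le2T^4$. Let $\mathcal G$ be the event that no point $(s,x)$ with $0\le s<L$ and $x\in K_{L+2T}$ is marked. Since $a=4d+5$,
\[
\P(\mathcal G^c)\le L\,|K_{L+2T}|\,p\le C/T .
\]
Combining this with (\ref{eq:typical}), we see that for large $T$,
\begin{equation}\label{eq:quenchedlower}
\E\big[e^{mh_L};\mathcal G\big]\ge\tfrac12e^{-m_0L^{2/3}} .
\end{equation}

We now slice according to the positions $x_0=0,x_1,\dots,x_k$ of the path at the times $0,t,\dots,kt$. Let $\mathcal C_t(s,x)$ be the translate of $\mathcal C_t$ by the vector $(s,x)$. On $\mathcal G$, the event $\mathcal C_t(jt,x)$ holds for all $0\le j<k$ and $x\in K_L$. Thus by (\ref{eq:split}),
\[
e^{mh_L}\mathbf 1_{\mathcal G}\le\sum_{x_1,\dots,x_k}\ \prod_{j=0}^{k-1}e^{mG_{jt,(j+1)t}(x_j,x_{j+1})}\,\mathbf 1_{\mathcal C_t(jt,x_j)} .
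\]
The factors in each product depend on disjoint sets of layers. By translation invariance, the right-hand side has expectation $(S_t^\circ)^k$. Comparing with (\ref{eq:quenchedlower}) gives
\[
S_t^\circ\ge2^{-1/k}e^{-m_0L^{2/3}/k}\ge2^{-1/k}e^{-2m_0T^{-1/3}},
\]
which is at least $1/2$ for large $T$.
\end{proof}

\subsection{Renewal at the First Mark}

We next define one cycle, in which the polymer travels to the first mark and crosses it. Let $b=2\rho n+1$. For each $t\in\mathcal T$, Lemma \ref{lem:clear} and the pigeonhole principle give a set $\Gamma_t$, which is the intersection of $K_t$ with a coset of $b\Z^d$, such that
\begin{equation}\label{eq:coset}
\sum_{x\in\Gamma_t}\E\big[e^{mG_{0,t}(0,x)};\,\mathcal C_t\big]\ge\frac1{2b^d}.
\end{equation}
The sets $x+K_n$, $x\in\Gamma_t$, are disjoint. Hence the points $(t,x)$, $x\in\Gamma_t$, are marked independently of each other and of layers $1,\dots,t$.

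For $t\in\mathcal T$ and $x\in\Gamma_t$, let $\mathcal E(t,x)$ be the event that $\mathcal C_t$ holds and that $(t,x)$ is the only marked point of $\{t\}\times\Gamma_t$. Put
\[
Y(t,x)=e^{mG_{0,t+n}(0,x+z)}\,\mathbf 1_{\mathcal E(t,x)},\qquad w=\sum_{t\in\mathcal T}\sum_{x\in\Gamma_t}\E Y(t,x).
\]
Note that $Y(t,x)$ depends only on layers $1,\dots,t+n$.

\begin{lem}\label{lem:cycle}
The events $\mathcal E(t,x)$ are pairwise disjoint. Moreover, $w\ge e$ if $T$ is large.
\end{lem}

\begin{proof}
Two such events with the same $t$ are disjoint by definition. If $t<t'$, then on $\mathcal E(t,x)$ the point $(t,x)$ is marked, with $t\in\{0,n,\dots,t'-n\}$ and $x\in K_{2T}$. So $\mathcal C_{t'}$ fails, which proves the first claim.

On $\mathcal E(t,x)$ we have $G_{0,t+n}(0,x+z)\ge G_{0,t}(0,x)+y$. The event that $(t,x)$ is the only marked point of $\{t\}\times\Gamma_t$ is independent of layers $1,\dots,t$, and for large $T$ its probability is at least $p(1-p|K_{2T}|)\ge p/2$. Using (\ref{eq:coset}) and $|\mathcal T|\ge T/(2n)$, we obtain
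\[
w\ge\frac T{2n}\cdot\frac1{2b^d}\cdot\frac{p\,e^{my}}2\ge\frac{c\,T^{1/2}}{n^{d+1}}\ge c\,T^{1/4},
\]
since $pe^{my}\ge T^{-1/2}$ and $n^{d+1}\le T^{(d+1)/a}\le T^{1/4}$.
\end{proof}

It remains to concatenate the cycles.

\begin{proof}[Proof of Proposition \ref{prop:step}]
Fix $j\ge1$, and consider sequences $\sigma=((t_1,x_1),\dots,(t_j,x_j))$ with $t_i\in\mathcal T$ and $x_i\in\Gamma_{t_i}$. Define space-time points by
\[
P_0=(0,0),\qquad P_i=P_{i-1}+(t_i+n,\,x_i+z).
\]
Let $Y_\sigma$ be the product, over $1\le i\le j$, of the variables $Y(t_i,x_i)$ translated by $P_{i-1}$. The factors depend on disjoint sets of layers, so
\[
\sum_\sigma\E Y_\sigma=w^j .
\]

For each realization of the environment, at most one of the $Y_\sigma$ is non-zero. Indeed, suppose that two sequences first differ at the index $i$. Then they have the same point $P_{i-1}$, and their $i$-th events are disjoint by Lemma \ref{lem:cycle}.

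If $P_j=(s,v)$, then $s\le3Tj$, and $Y_\sigma\le e^{mG_{0,s}(0,v)}$ by (\ref{eq:split}). It follows that
\[
\sum_\sigma Y_\sigma\le\sum_{s=1}^{3Tj}\sum_{v}e^{mG_{0,s}(0,v)} .
\]
We take expectations and use Lemma \ref{lem:cycle}, (\ref{eq:S}) and $\Lam(m)\ge0$ to get
\[
e^j\le w^j\le3Tj\,|K_{3Tj}|\,e^{3Tjm\Lam(m)} .
\]
Taking logarithms, dividing by $j$ and letting $j\to\infty$ yields $3Tm\Lam(m)\ge1$.
\end{proof}

This completes the proof of Theorem \ref{thm:moments}, and with it the proofs of Corollary \ref{cor:tail} and Theorem \ref{thm:fluct}.

\appendix

\section{Additivity and Concentration Estimates}\label{sec:app}

The two lemmas below are standard; see \cite{Comets,CV,AZ} for these and sharper statements. We include the proofs in order to cover our model and the case $\beta=\infty$. They do not use (\ref{eq:strong}). Let $\mathcal F_t$ be the $\sigma$-algebra generated by the weights up to time $t$.

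\begin{lem}\label{lem:additivity}
The limits defining $\Lam$ exist and are finite, and $\Lam$ is non-decreasing. For $t\ge1$ and finite $m\in(0,\beta]$ we have $\E h_t\le t\Lam(0)$ and
\[
e^{tm\Lam(m)}\le S_t(m)\le|K_t|\,\E e^{mh_t}\le|K_t|\,e^{tm\Lam(m)} .
\]
\end{lem}

\begin{proof}
Let $\nu(x)=e^{\beta(G_{0,s}(0,x)-h_s)}$ be the endpoint distribution at time $s$. For $\beta=\infty$, let $\nu$ be the point mass at the first maximizer of $G_{0,s}(0,\cdot)$. Put $h'(x)=\bigoplus_yG_{s,s+t}(x,y)$, which is independent of $\mathcal F_s$ and has the law of $h_t$. By (\ref{eq:split}) and Jensen's inequality, using $m\le\beta$,
\[
h_{s+t}\ge h_s+\sum_x\nu(x)h'(x),\qquad e^{mh_{s+t}}\ge e^{mh_s}\sum_x\nu(x)e^{mh'(x)} .
\]
Thus $\E h_t$ and $\log\E e^{mh_t}$ are superadditive. Also by (\ref{eq:split}), $\log S_t(m)$ is subadditive, and
\[
\E e^{mh_t}\le S_t(m)\le|K_t|\,\E e^{mh_t}.
\]
Since $\E h_1$ and $S_1(m)$ are finite and $\log|K_t|=o(t)$, Fekete's lemma gives the limits and the stated bounds. Monotonicity of $\Lam$ follows from Jensen's inequality.
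\end{proof}

\begin{lem}\label{lem:concentration}
Suppose that $\Lam(0)=0$. Then $\P(|h_t|>t^{2/3})\to0$ as $t\to\infty$, and $\Lam(m)\to0$ as $m\to0$.
\end{lem}

\begin{proof}
Let $t\ge3$. For $1\le i\le t$, let
\[
D_i=\E[h_t|\mathcal F_i]-\E[h_t|\mathcal F_{i-1}],\qquad \om_i^*=\max_{x\in K_t}|\om(i,x)| .
\]
Resampling the weights at time $i$ shows that $|D_i|\le\om_i^*+\E\om_i^*$. We have $\E e^{\om_i^*}\le Ct^d$, so Jensen's inequality gives $\E e^{\om_i^*/\log t}\le C$ and $\E\om_i^*\le C\log t$. Hence $\E[e^{|D_i|/\log t}\,|\,\mathcal F_{i-1}]\le C$. From the inequality $e^x\le1+x+x^2e^{|x|}$, we conclude that
\[
\E[e^{\lambda D_i}\,|\,\mathcal F_{i-1}]\le e^{C\lambda^2\log^2t}\qquad\text{for }|\lambda|\le1/(2\log t).
\]
Taking $\lambda=\pm t^{-1/2}$, we find that for large $t$,
\begin{equation}\label{eq:mgf}
\E\exp\big(\pm t^{-1/2}(h_t-\E h_t)\big)\le e^{C\log^2t}.
\end{equation}
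Lemma \ref{lem:additivity} with $m=t^{-1/2}$ now gives
\[
0\le t\Lam(t^{-1/2})\le\E h_t+C\sqrt t\log^2t,\qquad \E h_t\le0 .
\]
Therefore $\Lam(t^{-1/2})\to0$, which proves the second claim by monotonicity. It also follows that $|\E h_t|\le C\sqrt t\log^2t$. The first claim follows from this bound, (\ref{eq:mgf}) and Markov's inequality.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AR} L. Addario-Berry and B. Reed. Minima in branching random walks. \emph{Ann. Probab.} 37 (2009).
\bibitem{AZ} K. Alexander and N. Zygouras. Subgaussian concentration and rates of convergence in directed polymers. \emph{Electron. J. Probab.} 18 (2013).
\bibitem{AL} P. M. Aronow and P. Lopatto. Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model. arXiv:2609.09103 (2026).
\bibitem{ADH} A. Auffinger, M. Damron and J. Hanson. \emph{50 Years of First-Passage Percolation}. American Mathematical Society, 2017.
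\bibitem{BC} E. Bates and S. Chatterjee. Fluctuation lower bounds in planar random growth models. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).
\bibitem{BK} G. Ben Arous and P. Kivimae. The free energy of the elastic manifold. arXiv preprint (October 2024).
\bibitem{BK2} G. Ben Arous and P. Kivimae. Wandering exponents and the free energy of the high-dimensional elastic polymer. arXiv:2605.05631 (2026).
\bibitem{BG} T. Bodineau and G. Giacomin. On the localization transition of random copolymers near selective interfaces. \emph{J. Stat. Phys.} 117 (2004).
\bibitem{CM} F. Colaiori and M. A. Moore. Upper critical dimension, dynamic exponent, and scaling functions in the mode-coupling theory for the Kardar--Parisi--Zhang equation. \emph{Phys. Rev. Lett.} 86 (2001).
\bibitem{Comets} F. Comets. \emph{Directed Polymers in Random Environments}. Lecture Notes in Mathematics 2175, Springer, 2017.
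\bibitem{CV} F. Comets and V. Vargas. Majorizing multiplicative cascades for directed polymers in random media. \emph{ALEA} 2 (2006).
\bibitem{CD} J. Cook and B. Derrida. Directed polymers in a random medium: $1/d$ expansion and the $n$-tree approximation. \emph{J. Phys. A} 23 (1990).
\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas and R. Peled. Minimal surfaces in random environment. arXiv preprint (2024).
\bibitem{DS} B. Derrida and H. Spohn. Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.} 51 (1988).
\bibitem{Guerra} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233 (2003).
\bibitem{Junk} S. Junk. Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv preprint (2022).
\bibitem{JL1} S. Junk and H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv preprint (2024).
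\bibitem{JL2} S. Junk and H. Lacoin. Coincidence of critical points for directed polymers for general environments and random walks. arXiv preprint (2025).
\bibitem{LK} M. L\"assig and H. Kinzelbach. Upper critical dimension of the Kardar--Parisi--Zhang equation. \emph{Phys. Rev. Lett.} 78 (1997).
\bibitem{MPPR} E. Marinari, A. Pagnani, G. Parisi and Z. R\'acz. Width distributions and the upper critical dimension of Kardar--Parisi--Zhang interfaces. \emph{Phys. Rev. E} 65 (2002).
\bibitem{MP} M. M\'ezard and G. Parisi. Replica field theory for random manifolds. \emph{J. Phys. I} 1 (1991).
\bibitem{Nakajima} S. Nakajima. Divergence of shape fluctuation for general distributions in first-passage percolation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).
\bibitem{NP} C. Newman and M. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23 (1995).
\bibitem{PP} R. Pemantle and Y. Peres. Planar first-passage percolation times are not tight. In \emph{Probability and Phase Transition}, Kluwer, 1994.
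\bibitem{Piza} M. Piza. Directed polymers in a random environment: some results on fluctuations. \emph{J. Stat. Phys.} 89 (1997).
\end{thebibliography}

\end{document}
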